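\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\U{\mathrm U}
\newcommand\GL{\mathrm{GL}}
\newcommand\GU{\mathrm{GU}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Irr{\mathrm{Irr}}
\newcommand\ind{\mathrm{ind}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\tr{\mathrm{tr}}
\newcommand\Sh{\mathrm{Sh}}
\newcommand\oo{\mathfrak o}
\newcommand\dd{\mathfrak d}
\newcommand\sy[2]{\langle #1,#2\rangle}

\begin{document}

\title[Unitary groups over finite rings]{Weil representations and base change for unitary groups over finite rings}
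\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite ring of odd order with an involution. We show that every irreducible representation of the unitary group $\U(A)$ is induced from the tensor product of a Weil representation and a representation of a product of classical groups over finite fields, and that the inducing data are unique up to conjugacy. We use this to extend the base change theorems of Shintani and Kawanaka, with their character identities, from finite fields to all finite rings of odd order. We also show that the Ennola duality conjectured by Avni, Klopsch, Onn and Voll for $\GL_n$ and $\GU_n$ over finite local rings fails for every $n\geq4$ and every length $\ell\geq2$.
\end{abstract}

\maketitle

\section{Introduction}

The irreducible representations of $\SL_2(\Z/p^\ell)$ were found by decomposing Weil representations \cite{T,NW}. Weil representations were later built for classical groups of higher rank over finite rings, through Heisenberg groups in \cite{CMS} and through generators and relations in \cite{GPS}. Cruickshank, Guti\'errez Frez and Szechtman \cite{CGS} proved that the two methods agree for the unitary groups $\U(2m,B)$ over a wide class of finite rings $B$ with involution.

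It is natural to ask whether Weil representations account for all irreducible representations of these groups, as they do in rank one. Even over a quotient $\oo_\ell=\oo/\pi^\ell\oo$ of a compact discrete valuation ring, constructions have been available only in special cases. These include length two \cite{Si,SV}, type $A_2$ \cite{AKOV}, and regular characters \cite{KOS,SS,She}. The orbit method gives general information on degrees when the residue characteristic is large \cite{Had,J}.

In this paper we answer the question for the group
$$
\U(A)=\{g\in A^\times\,|\,g^*g=1\}
$$
of an arbitrary finite ring $A$ of odd order with involution. This covers the groups of \cite{CGS}, and the symplectic, orthogonal and unitary groups over $\oo_\ell$ of every rank and length in every odd residue characteristic.

We attach to $A$ a finite set of \emph{self-dual data}. A datum $\dd$ singles out a $*$-stable subring $C$ of $A$, a Heisenberg subquotient of $\U(C)$, and a Weil representation $W_\dd$ of $\U(C)$. If $\overline C$ is the semisimple quotient of $C$, then $\U(\overline C)$ is a product of classical groups over finite fields. Theorem \ref{main} states that
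\begin{equation}\label{bij}
\bigsqcup_{\dd}\Irr\,\U(\overline C)\longrightarrow\Irr\,\U(A),\qquad
\rho\mapsto\ind_{\U(C)}^{\U(A)}(W_\dd\otimes\rho),
\end{equation}
is a bijection, where $\dd$ runs through the self-dual data up to conjugacy. No cocycles intervene and no odd prime is excluded. A modular version is given in Corollary \ref{modular}.

Our second result concerns character values. Shintani \cite{Shi} lifted the irreducible characters of $\GL_n(q)$ to $\GL_n(q^m)$, and Kawanaka \cite{K1} lifted those of $\U_n(q)$ to $\GL_n(q^2)$. Theorem \ref{base} extends both results to all finite rings of odd order. In particular, let $G=\GL_n(\oo_\ell)$ and $G'=\GL_n(\oo'_\ell)$, where $\oo'/\oo$ is unramified of any degree $m$; or let $G=\GU_n(\oo_\ell)$ and $G'=\GL_n(\oo'_\ell)$ with $m=2$. Let $\sigma$ be the Frobenius automorphism of $G'$ with fixed group $G$. Then there is a bijection $\chi\mapsto\chi'$ from $\Irr\,G$ onto the $\sigma$-invariant members of $\Irr\,G'$ such that a suitable extension of $\chi'$ satisfies
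$$
\chi'(g\sigma)=\pm\chi\big(g\,\sigma(g)\cdots\sigma^{m-1}(g)\big),\quad g\in G'.
$$
The argument on the right is understood up to conjugacy, and $m$ may be divisible by the residue characteristic. To our knowledge this is new for these groups; base change for unipotent algebra groups was studied in \cite{B1}.

Over a finite field there is another link between unitary and linear groups, the Ennola duality $q\mapsto-q$ \cite{K2}. Avni, Klopsch, Onn and Voll established it for the character degrees of $\GL_3(\oo_\ell)$ and $\GU_3(\oo_\ell)$, under restrictions on the residue characteristic, and conjectured it for all $n$ \cite[Conjecture 1.6]{AKOV}. The degrees of $\GU_n(\oo_\ell)$ do have the predicted shape (Corollary \ref{hooks}). However, Theorem \ref{ennola} shows that the conjecture fails whenever $n\geq4$ and $\ell\geq2$. For instance, $(q^4-1)(q^3-1)(q+1)$ is a degree of $\GL_4(\oo_2)$, while $(q^4-1)(q^3+1)(q-1)$ is not a degree of $\GU_4(\oo_2)$.

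Let us indicate the origin of our methods. The descent through subrings in \S\ref{data} follows the proofs of Gutkin's conjecture for algebra groups by Halasi \cite{Hal} and Boyarchenko \cite{B2}. Lemma \ref{pair} is a form of their commutator lemma, which we derive from the identities satisfied by Dennis--Stein symbols \cite{DS}. Andr\'e \cite{An} treated nilpotent algebras with involution by means of the Glauberman correspondence, and the first step in the proof of Theorem \ref{main} is an abelian case of that correspondence. The shape of (\ref{bij}) is familiar from the supercuspidal representations of Yu \cite{Y}. Norms on $K_1$ are used for base change in \cite{B1}. Besides the theorems of Shintani and Kawanaka, our proof of base change relies on that of Henniart and Wang \cite{HW} for Weil representations.

We do not list the conjugacy classes of data; this contains the problem of classifying matrices over $\oo_\ell$ up to similarity. Nor do we treat rings of even order, or base change for symplectic and orthogonal groups.

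\section{Basic assumptions}\label{basic}

We fix an odd prime $p$. Unless otherwise stated, rings are finite of $p$-power order and have an identity, which is shared by their subrings. A ring of odd order is a product of rings of odd prime power order, so this is no restriction. We write $J(C)$ for the Jacobson radical of $C$ and $\overline C=C/J(C)$. Matrix units are denoted by $E_{ij}$, and $[g,h]=ghg^{-1}h^{-1}$. Square roots in a group of odd order are taken within that group.

If $C$ has an involution, then $\sigma(g)=(g^*)^{-1}$ is an automorphism of $C^\times$ with fixed group $\U(C)$. For a $*$-stable ideal $I\subseteq J(C)$ we set $\U(I)=\U(C)\cap(1+I)$. We will often use the following fact:

(F) An involutory permutation of a set of odd size has a fixed point. In particular, $\sigma$-fixed elements lift modulo any $\sigma$-stable normal subgroup of odd order.

Thus $\U(C)/\U(J(C))\cong\U(\overline C)$. By Wedderburn's theorems, this is a product of general linear, unitary, symplectic and orthogonal groups over finite fields.

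\section{Triples and data}\label{data}

Let $I\subseteq J(C)$ be an ideal of a ring $C$ and let $\phi$ be a linear character of $1+I$. For $a,x\in C$ with $ax,xa\in I$ we define the symbol
$$
\sy ax=\phi(1-ax)\phi(1-xa)^{-1}=\sy xa^{-1}.
$$
Setting $x'=x(1-ax)^{-1}=(1-xa)^{-1}x$, we have
\begin{equation}\label{fact}
1-(a+b)x=(1-bx')(1-ax),\qquad 1-x(a+b)=(1-xa)(1-x'b).
\end{equation}
Hence, with $a'=a(1-xa)^{-1}$ and whenever the symbols are defined,
\begin{equation}\label{add}
\sy{a+b}x=\sy ax\sy b{x'},\qquad \sy a{x+y}=\sy ax\sy{a'}y.
\end{equation}
Directly from the definition,
\begin{equation}\label{mult}
\sy{ab}x=\sy a{bx}\sy b{xa}.
\end{equation}

\begin{lemma}\label{cent}
The set $C_\phi=\{a\in C\,|\,\sy ax=1\text{ for all }x\in I\}$ is a subring containing $I$ and the center of $C$. Its unit group is the stabilizer of $\phi$ in $C^\times$.
\end{lemma}

\begin{proof}
It contains the center, and is a subring by (\ref{add}) and (\ref{mult}). If $a\in C^\times$ then $\sy a{xa^{-1}}=\phi(1-axa^{-1})\phi(1-x)^{-1}$, which proves the last assertion. Since $1+I$ stabilizes $\phi$, we have $I\subseteq C_\phi$.
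\end{proof}

We call $(C,I,\phi)$ a \emph{triple} if $C_\phi=C$.

\begin{lemma}\label{pair}
Let $(C,I,\phi)$ be a triple and $J=J(C)$. Let $Y$ be an ideal with $I\subseteq Y\subseteq J$ and $JY+YJ\subseteq I$. Then the symbol is a bicharacter of $J/I\times Y/I$, and for $a\in J$, $y\in Y$, $c\in C$ we have
$$
\sy{ac}y=\sy a{cy},\qquad\sy{ca}y=\sy a{yc},\qquad\phi([1-a,1-y])=\sy ay^{-1}.
$$
\end{lemma}

\begin{proof}
A symbol with an argument in $I$ is trivial. By (\ref{add}), $\sy ay$ therefore depends only on $a$ and $y$ modulo $I$. The primed elements in (\ref{add}) are congruent modulo $I$ to the unprimed ones, so the symbol is a bicharacter. The first two formulas follow from (\ref{mult}), as $ay,ya\in I$.

Put $y_1=y(1-a)^{-1}$ and $y_2=y_1(1-y_1)^{-1}$, so that $y_2\equiv y\bmod I$. Then
$$
(1-a)(1-y)(1-a)^{-1}=(1+ay_2)(1-y_1),\qquad 1-y=(1-y_1)(1+y_2a).
$$
Since $\phi$ is $C^\times$-invariant, its value on the commutator is $\sy a{-y_2}=\sy ay^{-1}$.
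\end{proof}

We associate an ideal $I^+$ to the triple $(C,I,\phi)$ as follows.
\begin{itemize}
\item If $J^2\not\subseteq I$, let $I^+=I+J^k$, where $k\geq2$ is largest with $J^k\not\subseteq I$.
\item If $J^2\subseteq I$, let $I^+=\{y\in J\,|\,\sy ay=1\text{ for all }a\in J\}$.
\end{itemize}
The second set is an ideal by Lemma \ref{pair}. In the first case the same lemma gives $\sy{J^2}{I^+}=1$. Thus, in both cases,
\begin{equation}\label{abelian}
(I^+)^2\subseteq I\quad\text{and}\quad(1+I^+)/\ker\phi\text{ is abelian.}
\end{equation}
The triple is \emph{terminal} if $I^+=I$. Otherwise, its \emph{successors} are the triples $(C_{\phi^+},I^+,\phi^+)$, where $\phi^+$ is any extension of $\phi$ to a linear character of $1+I^+$.

A \emph{datum} of a ring $A$ is a sequence of triples that starts with $(A,0,1)$, continues by successors, and ends with a terminal triple. The ideals increase strictly, so every such process ends. All rings in a datum contain the center of $A$. By Lemma \ref{cent}, the stabilizer in $A^\times$ of an initial segment ending in $(C,I,\phi)$ is $C^\times$.

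Suppose $A$ has an involution. A triple is \emph{self-dual} if $C$ and $I$ are $*$-stable and $\phi$ is $\sigma$-invariant. In this case $\sy{a^*}{x^*}=\sy ax$. Hence $I^+$ is $*$-stable, and every $\sigma$-invariant $\phi^+$ gives a self-dual successor. A datum is self-dual if all its triples are.

\section{The Schr\"odinger representation}\label{schro}

In this section $(C,I,\phi)$ is a terminal triple, $J=J(C)$ and $V=J/I$. Then $J^2\subseteq I$, and $1+x\mapsto x+I$ identifies $(1+J)/(1+I)$ with $V$. We write $\bar g$ for the image of $g$. By Lemma \ref{pair},
$$
\beta(\bar g,\bar h)=\phi([g,h])=\sy{\bar g}{\bar h}^{-1}
$$
is a nondegenerate alternating bicharacter of $V$. Central elements of $J$ have trivial symbols, so they lie in $I$. In particular $p\in I$, and $V$ is a symplectic space over $\F_p$.

A \emph{quadratic character} is a function $\Phi:1+J\to\C^\times$ extending $\phi$ and satisfying
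$$
\Phi(gh)=\Phi(g)\Phi(h)\beta(\bar g,\bar h)^{1/2}.
$$
The group $(1+J)/\ker\phi$ has odd order and class at most $2$, so Baer's operation $gh[g,h]^{-1/2}$ makes it an abelian group. The quadratic characters are the characters of this abelian group that extend $\phi$. There are $|V|$ of them, and conjugation by $k\in1+J$ multiplies $\Phi$ by $\beta(\bar k,\cdot)$. We fix one. If the triple is self-dual we take it to be $\sigma$-invariant, by (F); any two such choices are conjugate under $\U(J)$.

\begin{lemma}\label{split}
The set $C_\Phi=\{a\in C\,|\,\Phi(1-ax)=\Phi(1-xa)\text{ for all }x\in J\}$ is a subring containing the center of $C$, and
$$
C=C_\Phi+J,\qquad C_\Phi\cap J=I.
$$
Its units stabilize $\Phi$. In the self-dual case it is $*$-stable.
\end{lemma}

\begin{proof}
Set $D(a,x)=\Phi(1-ax)\Phi(1-xa)^{-1}$ for $a\in C$, $x\in J$. Given $y\in J$, put $y'=(1-xa)^{-1}y\equiv y\bmod I$. Then
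$$
1-a(x+y)=(1-ax)(1-ay'),\qquad1-(x+y)a=(1-xa)(1-y'a),
$$
and $\beta(ax,ay)=\beta(x,aya)=\beta(xa,ya)$ by Lemma \ref{pair}. Therefore $D(a,x+y)=D(a,x)D(a,y')$. As $D(a,I)=1$, it follows that $D(a,\cdot)$ is a character of $V$.

Likewise, (\ref{fact}) and $\beta(bx,ax)=\beta(x,axb)=\beta(xa,xb)$ show that $D$ is additive in $a$. Thus $a\mapsto D(a,\cdot)$ is a homomorphism from $C^+$, the additive group of $C$, to the dual of $V$. Its kernel is $C_\Phi$. On $J$ it is given by the symbol, so it maps $J$ onto the dual of $V$ with kernel $I$. This proves the displayed equations.

Since $D$ satisfies (\ref{mult}), $C_\Phi$ is a subring, and its units stabilize $\Phi$ as in Lemma \ref{cent}. Finally, $\Phi(g^{-1})=\Phi(g)^{-1}$, so in the self-dual case $D(a^*,x^*)=D(a,x)$.
\end{proof}

Note that $(C_\Phi,I,\phi)$ is a triple with $J(C_\Phi)=I$.

\begin{lemma}\label{ext}
Let $(B,I,\phi)$ be a triple with $I=J(B)$. Then $\phi$ has a unique extension to a linear character $\hat\phi$ of $B^\times$ of $p$-power order.
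\end{lemma}

\begin{proof}
By Clark's theorem \cite{Cl}, $B$ has a subring $R$ that is a product of matrix rings over Galois rings and satisfies $R+I=B$ and $R\cap I=pR$. Consider a factor $M(k,R_0)$, and let $x\in pR_0$ and $i\neq j$. The equations $\sy{E_{ii}}{xE_{ij}}=1=\sy{E_{ij}}{xE_{ji}}$ say that
$$
\phi(1-xE_{ij})=1,\qquad\phi(1-xE_{ii})=\phi(1-xE_{jj}).
$$
By Gaussian elimination, $\phi$ is a character of the determinant on $1+pM(k,R_0)$. Hence $\phi|_{1+pR}$ extends to $R^\times$. As $\phi$ is invariant, it extends to $B^\times=R^\times(1+I)$, and we take the $p$-part of an extension. Uniqueness holds because $\GL_k(Q)$, $Q$ a power of $p$, has no quotient of order $p$.
\end{proof}

Let $H(V)=\C^\times\times V$ be the Heisenberg group, with product
$$
(z,v)(z',v')=(zz'\beta(v,v')^{1/2},v+v').
$$
It has a unique irreducible representation on which $\C^\times$ acts by scalar multiplication, the Schr\"odinger representation, of degree $|V|^{1/2}$. The map $g\mapsto(\Phi(g),\bar g)$ is a homomorphism $1+J\to H(V)$, equivariant under $C_\Phi^\times$. We let $S$ be the pullback of the Schr\"odinger representation. It is the only irreducible representation of $1+J$ lying over $\phi$.

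In the self-dual case $\sigma$ acts on $V$ by $v\mapsto-v^*$ and preserves $\beta$. Its eigenspaces are orthogonal, so
$$
V_+=\{v\in V\,|\,v^*=-v\}
$$
is nondegenerate. By (F), $V_+=\U(J)/\U(I)$. In the same way we obtain a representation $S_+$ of $\U(J)$ of degree $|V_+|^{1/2}$, the only irreducible one lying over $\phi|_{\U(I)}$.

\section{The Weil representation}\label{weil}

The Schr\"odinger representation extends to $\Sp(V)\ltimes H(V)$ by means of the Weil representation $\omega$; see \cite{Ge} or \cite[\S\S6--7]{CGS}. For $\Sp_2(3)$, where the extension is not unique, we take the standard one of \cite{Ge}. We write $\omega_+$ for the Weil representation of $\Sp(V_+)$.

Let $\dd$ be a datum with terminal triple $(C,I,\phi)$, and let $\hat\phi$ be the character of $C_\Phi^\times$ given by Lemma \ref{ext}. The group $C_\Phi^\times$ acts on $V$ by conjugation, and $1+I$ acts trivially. By Lemma \ref{split}, $C^\times=C_\Phi^\times(1+J)$ and the two factors meet in $1+I$. Hence
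\begin{equation}\label{kappa}
\kappa_\dd(cg)=\hat\phi(c)\,\omega(c)\,S(g),\qquad c\in C_\Phi^\times,\ g\in1+J,
\end{equation}
defines a representation of $C^\times$ extending $S$.

If $\dd$ is self-dual then $\U(C)=\U(C_\Phi)\U(J)$ by (F), and
\begin{equation}\label{W}
W_\dd(cg)=\hat\phi(c)\,\omega_+(c)\,S_+(g),\qquad c\in\U(C_\Phi),\ g\in\U(J),
\end{equation}
defines a representation of $\U(C)$ extending $S_+$. Up to equivalence, neither representation depends on the choice of $\Phi$.

\begin{theorem}\label{main}
Let $A$ be a ring with involution, and let $\dd$ run through representatives of the $\U(A)$-conjugacy classes of self-dual data. Write $(C,I,\phi)$ for the terminal triple of $\dd$, and let $\rho$ run through $\Irr\,\U(\overline C)$. Then the representations
$$
\ind_{\U(C)}^{\U(A)}(W_\dd\otimes\rho)
$$
are irreducible and pairwise inequivalent, and every irreducible representation of $\U(A)$ is one of them. Their degrees are $[\U(A):\U(C)]\,|V_+|^{1/2}\rho(1)$.

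Likewise, for any ring $A$, the irreducible representations of $A^\times$ are the $\ind_{C^\times}^{A^\times}(\kappa_\dd\otimes\rho)$, with $\dd$ any datum up to conjugacy and $\rho\in\Irr\,\overline C^\times$.
\end{theorem}

\begin{proof}
Given a self-dual triple, let $\Irr(\U(C)|\phi)$ be the set of irreducible characters of $\U(C)$ lying over $\phi|_{\U(I)}$. For $(A,0,1)$ this is $\Irr\,\U(A)$.

Suppose the triple is not terminal. By (\ref{abelian}), $P=(1+I^+)/\ker\phi$ is abelian of odd order, so $P=P^\sigma\times[P,\sigma]$. By (F), $P^\sigma$ is the image of $\U(I^+)$ and $(1+I)/\ker\phi$ is the image of $\U(I)$. Thus restriction is a bijection from the $\sigma$-invariant extensions $\phi^+$ of $\phi$ onto the irreducible characters of $\U(I^+)$ lying over $\phi|_{\U(I)}$. This bijection commutes with $\U(C)$. By Lemma \ref{cent}, the stabilizer of $\phi^+|_{\U(I^+)}$ in $\U(C)$ is therefore $\U(C_{\phi^+})$. The Clifford correspondence \cite[Theorem 6.11]{Is} shows that induction is a bijection
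$$
\bigsqcup_{\phi^+}\Irr(\U(C_{\phi^+})|\phi^+)\longrightarrow\Irr(\U(C)|\phi),
$$
where $\phi^+$ runs through the $\sigma$-invariant extensions up to $\U(C)$-conjugacy.

Iterating, we find that $\Irr\,\U(A)$ is the disjoint union, over the classes of self-dual data, of the sets induced from $\Irr(\U(C)|\phi)$ with $(C,I,\phi)$ terminal. In the terminal case, the members of $\Irr(\U(C)|\phi)$ are the characters lying over $S_+$. Since $W_\dd$ extends $S_+$, Gallagher's theorem \cite[Corollary 6.17]{Is} shows that these are the $W_\dd\otimes\rho$, without repetitions.

The last assertion is proved by the same argument with $\sigma$ omitted.
\end{proof}

\begin{cor}\label{modular}
Let $k$ be an algebraically closed field of characteristic different from $p$. With $\dd$ as in Theorem \ref{main} and $d(\dd)=[\U(A):\U(C)]\,|V_+|^{1/2}$, we have
$$
k\U(A)\cong\prod_\dd M\big(d(\dd),k\U(\overline C)\big).
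$$
\end{cor}

\begin{proof}
All linear characters used above have $p$-power order, so they may be read in $k$. The representation $W_\dd$ can be reduced to $k$, and stays irreducible on the $p$-group $\U(J)$. Let $f$ be the idempotent of $k\U(I)$ attached to $\phi$. The Clifford correspondences above express $k\U(A)$ as the product of the rings $M([\U(A):\U(C)],k\U(C)f)$. For a terminal triple, $g\mapsto W_\dd(g)\otimes g\U(J)$ maps $k\U(C)f$ onto $\mathrm{End}(W_\dd)\otimes k\U(\overline C)$ by Burnside's theorem. Both algebras have dimension $|V_+||\U(\overline C)|$.
\end{proof}

\section{Conjugacy classes and norms}\label{norms}

Until the end of \S\ref{bc} we consider two situations at once.

(H) \emph{The hermitian case.} The ring $A$ has an involution and a central unit $\iota$ with $\iota^*=-\iota$. We take $m=2$, with $\sigma$ as before. A subring $C$ is \emph{admissible} if it is $*$-stable and contains $\iota$. We set $C'=C$ and $G(C)=\U(C)$.

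(L) \emph{The linear case.} The ring $A$ is an algebra over the ring $\Lambda$ of Witt vectors of $\F_q$, $q$ a power of $p$. We let $\Lambda'$ be the ring of Witt vectors of $\F_{q^m}$, where $m\geq1$ is arbitrary. For a $\Lambda$-module $X$ we set $X'=X\otimes_\Lambda\Lambda'$, with $\sigma$ acting through the Frobenius automorphism of $\Lambda'/\Lambda$. The admissible subrings are the $\Lambda$-subalgebras, and $G(C)=C^\times$.

In both cases $\sigma^m=1$, and $G(C)$ is the fixed group of $\sigma$ in $C'^\times$. In $C'^\times\rtimes\langle\sigma\rangle$ we have
$$
(g\sigma)^m=N(g):=g\,\sigma(g)\cdots\sigma^{m-1}(g).
$$

\begin{lemma}\label{h90}
Let $C$ be admissible. If $x\in C'^\times$ and $N(x)=1$, then $x=y^{-1}\sigma(y)$ for some $y\in C'^\times$. If $C$ is commutative, then $N:C'^\times\to G(C)$ is surjective.
\end{lemma}

\begin{proof}
Suppose first that $C$ is semisimple. Factor by factor, $G(C)$ and $C'^\times$ are the groups of points of a connected algebraic group over a finite field and over its extension of degree $m$. Both assertions then follow from Lang's theorem. In general, $1+J(C')$ is filtered by the powers of the radical. The layers are cohomologically trivial $\langle\sigma\rangle$-modules: they have odd order in case (H), and are of the form $X\otimes_{\F_q}\F_{q^m}$ in case (L). We conclude by successive approximation.
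\end{proof}

For $u\in G(A)$, let $E_u$ be the smallest admissible subring containing $u$. It is generated by $u$ and central elements. We choose $t_u\in E_u'^\times$ with $N(t_u)=u$.

\begin{lemma}\label{classes}
The map $u\mapsto t_u\sigma$ induces a bijection from the conjugacy classes of $G(A)$ onto the $A'^\times$-conjugacy classes in $A'^\times\sigma$. It preserves centralizers. The class of $g\sigma$ corresponds to the unique class of $G(A)$ that is conjugate to $N(g)$ in $A'^\times$.
\end{lemma}

\begin{proof}
An element of $A'^\times$ commuting with $t_u\sigma$ commutes with $u$, hence with $t_u$, hence with $\sigma$. So the centralizer of $t_u\sigma$ in $A'^\times$ is the centralizer $Z(u)$ of $u$ in $G(A)$.

Suppose $u$ and $xux^{-1}$ both lie in $G(A)$, where $x\in A'^\times$. Then $x^{-1}\sigma(x)$ commutes with $u$ and has norm $1$. Apply Lemma \ref{h90} to the centralizer of $u$ in $A$. We get $x^{-1}\sigma(x)=y^{-1}\sigma(y)$ with $y$ commuting with $u$. Then $xy^{-1}\in G(A)$ conjugates $u$ to $xux^{-1}$.

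Thus representatives $u$ of distinct classes give distinct classes in $A'^\times\sigma$. These contain $\sum_u|A'^\times|/|Z(u)|=|A'^\times|$ elements in all, so they exhaust the coset.
\end{proof}

For a class function $f$ on $A'^\times\sigma$ we define $\Sh(f)(u)=f(t_u\sigma)$. By Lemma \ref{classes}, $\Sh$ is an isometry onto the space of class functions on $G(A)$. It commutes with products, with inflation from $\overline A$, and with restriction to admissible subrings. By Frobenius reciprocity it also commutes with induction from admissible subrings.

\section{Lifting a datum}\label{lift}

In case (H) we assume in this section that the center of $A$ is local. We let $F'$ be its residue field and $F$ the fixed field of $*$, so that $[F':F]=2$. All data of $A$ are taken to be self-dual, and we set $V_0=V_+$. In case (L) we set $F=\F_q$, $F'=\F_{q^m}$, $V_0=V$ and $W_\dd=\kappa_\dd$.

\begin{prop}\label{liftd}
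Let $\dd$ be a datum of $A$ with terminal triple $(C,I,\phi)$ and quadratic character $\Phi$. There is a $\sigma$-stable datum $\dd'$ of $A'$, with terminal triple $(C',I',\phi')$ and a $\sigma$-invariant quadratic character $\Phi'$, having the following properties.
\begin{enumerate}
\item $C'_{\Phi'}=(C_\Phi)'$.
\item $\hat\phi'(t_u)=\hat\phi(u)$ for all $u\in G(C_\Phi)$.
\item The symplectic space of $\dd'$ is $V'=V_0\otimes_FF'$, with $\sigma$ acting through $F'$. There are a symplectic $F$-form $\{\,,\}$ on $V_0$ and a character $\psi$ of $F$ such that $\beta=\psi\circ\{\,,\}$ on $V_0$ and $\beta'=\psi\circ\Tr_{F'/F}\circ\{\,,\}$ on $V'$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof in the hermitian case]
Replace every character in $\dd$ by its square. This squares all symbols, whose values have odd order. So we obtain a datum $\dd'$ with the same rings and ideals, and we take $\Phi'=\Phi^2$. Then (1) is clear. By uniqueness $\hat\phi$ is $\sigma$-invariant, whence $\hat\phi(t_u)^2=\hat\phi(t_u\sigma(t_u))=\hat\phi(u)$. This is (2).

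The radical of the center of $A$ lies in $I$, so $V$ is an $F'$-space. The map $\sigma$ is semilinear, so $V=V_+\otimes_FF'$. Fix a nontrivial character $\psi_0$ of $F$. By Lemma \ref{pair}, $\beta=\psi_0\circ\Tr_{F'/F}\circ\{\,,\}$ for a unique symplectic $F'$-form on $V$. As $\sigma$ preserves $\beta$, this form is $F$-valued on $V_+$. Now (3) holds with $\psi=\psi_0^2$.
\end{proof}

\begin{proof}[Proof in the linear case]
Let $(C,I,\phi)$ be any triple of $\dd$. We use the following known fact \cite[\S2]{Sw}: as $I\subseteq J(C)$, the group $K_1(C,I)$ is the quotient of $1+I$ by the elements $(1-ax)(1-xa)^{-1}$, $a\in C$, $x\in I$, and the analogous elements formed from matrices vanish in it. Thus there is a triple $(M(m,C),M(m,I),\phi_m)$ with
$$
\phi_m(1-xE_{ii})=\phi(1-x),\qquad\phi_m(1-xE_{ij})=1\quad(i\neq j,\ x\in I).
$$
A $\Lambda$-basis of $\Lambda'$ embeds $C'$ in $M(m,C)$. Let $\phi'$ be the restriction of $\phi_m$ to $1+I'$. Then $(C',I',\phi')$ is a triple. It is $\sigma$-stable, because $\sigma$ is induced by conjugation by an element of $\GL(m,\Lambda)$.

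We check that these triples form a datum. Let $(C_{\phi^+},I^+,\phi^+)$ be the successor of $(C,I,\phi)$ in $\dd$. The symbol of $\phi^+$ on $C\times I^+$ is trivial on $C\times I$ and on $I^+\times I^+$. Since $(I^+)^2\subseteq I$, (\ref{add}) shows that it is a bicharacter. The same holds for the symbol of $\phi^+_m$ on $M(m,C)\times M(m,I^+)$. Now $\sy{aE_{ij}}{yE_{kl}}$ equals $\sy ay$ if $(k,l)=(j,i)$, and is $1$ otherwise. Therefore
\begin{equation}\label{trace}
\sy{a\otimes\lambda}{y\otimes\mu}=\sy a{\Tr_{\Lambda'/\Lambda}(\lambda\mu)\,y},\qquad\lambda,\mu\in\Lambda',
\end{equation}
for $a\in C$ and $y\in I^+$. When $J^2\subseteq I$, the same formula holds for the symbol of $\phi$ on $J\times J$, by Lemma \ref{pair}. The trace form of $\Lambda'/\Lambda$ is perfect, so annihilators with respect to these symbols commute with $X\mapsto X'$. So do radicals and their powers. It follows that $(I')^+=(I^+)'$ and $C'_{(\phi^+)'}=(C_{\phi^+})'$. Hence we have a datum $\dd'$, and (\ref{trace}) also gives (3).

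Now let $(C,I,\phi)$ be terminal, and let $\Psi$ be a quadratic character for $\dd'$. Both $C'_\Psi/I'$ and $(C_\Phi)'/I'$ are complements to the radical of the $\F_p$-algebra $C'/I'$. By Malcev's theorem we may conjugate $\Psi$ so that they coincide. The quadratic characters giving this same ring are the $\Psi\cdot\beta'(w,\cdot)$, where $w\in V'$ commutes with $(C_\Phi)'$. These $w$ form a $\sigma$-stable $F'$-subspace, which is cohomologically trivial. So one of these characters is $\sigma$-invariant, and we get (1).

Apply Lemma \ref{ext} to extend $\phi_m$ to a character $\hat\phi_m$ of $\GL(m,C_\Phi)$. By uniqueness, it restricts to $\hat\phi'$ on $(C_\Phi)'^\times$ and to $\hat\phi$ on the matrices $\mathrm{diag}(c,1,\dots,1)$. As $E_u$ is commutative of odd order, every linear character of $\GL(m,E_u)$ factors through the determinant. Since $\det t_u=N(t_u)=u$, we obtain (2).
\end{proof}

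\section{Base change}\label{bc}

\begin{theorem}\label{base}
Assume (H) or (L). For every $\chi\in\Irr\,G(A)$ there is a unique $\sigma$-invariant $\chi'\in\Irr\,A'^\times$ having an extension to $A'^\times\rtimes\langle\sigma\rangle$ such that
$$
\chi'(g\sigma)=\pm\chi(u),\qquad g\in A'^\times,
$$
where $u\in G(A)$ is conjugate to $N(g)$ and the sign is independent of $g$. The map $\chi\mapsto\chi'$ is a bijection onto the set of $\sigma$-invariant irreducible characters of $A'^\times$.
\end{theorem}

We rely on two results over finite fields of odd order.

(R1) Theorem \ref{base} holds for $\GL_n(Q)\subset\GL_n(Q^m)$ \cite{Shi} and for $\U_n(Q)\subset\GL_n(Q^2)$ \cite{K1}.

(R2) Let $V_0$ be a symplectic space over $F$ and let $\sigma$ be the Frobenius map of an extension $F'/F$ of degree $m$. The Weil representation of $\Sp(V_0\otimes F')\ltimes H(V_0\otimes F')$ attached to $\psi\circ\Tr_{F'/F}$ extends to the semidirect product with $\langle\sigma\rangle$ so that the following holds. If $g\in\Sp(V_0\otimes F')$ and $g=x^{-1}\sigma(x)$ over an algebraic closure of $F$, then its character at $g\sigma$ equals the Weil character of $\Sp(V_0)$ attached to $\psi$ at $xN(g)x^{-1}$ \cite{HW}.

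\begin{proof}
We first prove existence, which is compatible with products of rings. In case (H), suppose $A$ is a product of two rings exchanged by $*$. Then $A^\times\cong G(A)\times G(A)$ with $\sigma$ swapping the factors, and we may take $\chi'=\chi\otimes\chi$. So in case (H) we may assume that the center of $A$ is local.

For semisimple $A$, existence follows from (R1). Indeed, if $\sigma$ permutes $r$ simple factors of $A'$ cyclically, we take the $r$-fold tensor product of the lift for one factor and $\sigma^r$. Here $\sigma^r$ may be any generator of the relevant Galois group. This is harmless, because raising the elements of a finite group to a power prime to its order acts on characters by Galois conjugation.

In general, Theorem \ref{main} gives $\chi=\ind_{G(C)}^{G(A)}(W_\dd\otimes\rho)$. Let $\dd'$ be as in Proposition \ref{liftd}. Since $\Phi'$ and $\hat\phi'$ are $\sigma$-invariant, we may extend $\kappa_{\dd'}$ to $C'^\times\rtimes\langle\sigma\rangle$ by letting $\sigma$ act as in (R2). We claim that, at the level of characters,
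\begin{equation}\label{claim}
\Sh(\kappa_{\dd'})=W_\dd.
\end{equation}

Let $u\in G(C_\Phi)$. The image of $E_u'^\times$ in $\Sp(V')$ consists of $F'$-points of a connected commutative $F$-subgroup. This subgroup is the image of the unit group (in case (H), the unitary group) of the commutative algebra generated by $u$ and the scalars in $C/I$. By Lang's theorem, for $g$ the image of $t_u$ we may choose $x$ in this subgroup. Then $xN(g)x^{-1}$ is the image of $u$. Now (\ref{kappa}), (\ref{W}), (R2) and Proposition \ref{liftd} show that (\ref{claim}) holds at $u$.

Next, the character of $W_\dd$ vanishes off the conjugates of $G(C_\Phi)$. To see this, write an element of $G(C)$ as $sg$, with $s\in G(C_\Phi)$ and $g\in G(C)\cap(1+J)$. If $\bar g\in(s-1)V_0$, then $sg$ is conjugate to an element of $s(1+I)$, which lies in $C_\Phi$. Otherwise there is $w\in V_0$ fixed by $s$ with $\beta(w,\bar g)\neq1$. Conjugation by the operator of $(1,w)\in H(V_0)$ then multiplies $W_\dd(sg)$ by a scalar different from $1$, so its trace is $0$.

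The same argument shows that, on $C'^\times\sigma$, the character of $\kappa_{\dd'}$ vanishes off the conjugates of $(C_\Phi)'^\times\sigma$. By Lemma \ref{classes}, applied to $C_\Phi$ and to $C$, these two sets of classes correspond. This proves (\ref{claim}).

Let $\rho'$ be the extended lift of $\rho$ for the semisimple ring $\overline C$, and let $\chi'$ be induced from $\kappa_{\dd'}\otimes\rho'$ to $A'^\times\rtimes\langle\sigma\rangle$. By Theorem \ref{main}, $\chi'$ is irreducible on $A'^\times$. By (\ref{claim}) and the properties of $\Sh$,
$$
\Sh(\chi')=\pm\ind_{G(C)}^{G(A)}(W_\dd\otimes\rho)=\pm\chi.
$$

Finally, choose one extension of each $\sigma$-invariant irreducible character of $A'^\times$. Their restrictions to $A'^\times\sigma$ are orthonormal, and another choice multiplies them by roots of unity. As $\Sh$ is an isometry and $\Irr\,G(A)$ is an orthonormal basis, uniqueness and bijectivity follow.
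\end{proof}

\section{Ennola duality}\label{enn}

Let $\oo$ be a compact discrete valuation ring with uniformizer $\pi$ and residue field $\F_q$, $q$ odd. Let $\oo'$ be its unramified quadratic extension. Then $\GU_n(\oo_\ell)=\U(M(n,\oo'_\ell))$, the involution being the conjugate transpose. We set $b_h=q^h-(-1)^h$.

A \emph{hook multiset of weight $w$} is a union of multisets $d_j\cdot\{\text{hook lengths of }\mu_j\}$, where the $\mu_j$ are partitions, $d_j\geq1$ and $\sum d_j|\mu_j|=w$. The degree formulas over finite fields (see \cite[Chapter IV]{M} and \cite{TV}) say the following. For $\GL_w(Q)$, with $\epsilon=1$, and for $\U_w(Q)$, with $\epsilon=-1$, the group order divided by any character degree is a power of $Q$ times $\prod_{h\in H}(Q^h-\epsilon^h)$, for some hook multiset $H$ of weight $w$.

\begin{cor}\label{hooks}
Every character degree of $\GU_n(\oo_\ell)$ has the form
$$
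q^a\,b_1b_2\cdots b_n\Big/\prod_{h\in H}b_h,
$$
where $H$ is a hook multiset of weight at most $n$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, the group order divided by the degree is
$$
|\U(I)|\,|V_+|^{1/2}\,|\U(\overline C)|/\rho(1).
$$
The Cayley transform matches $\U(I)$ with the skew elements of $I$, which form an $\oo$-module, and $V_+$ is symplectic over $\F_q$. So the first two factors are powers of $q$. The involution is nontrivial on the central subfield $\F_{q^2}$ of $\overline C$. Hence $\U(\overline C)$ is a product of groups $\U_k(q^d)$ with $d$ odd and groups $\GL_k(q^d)$ with $d$ even. Every simple $C$-module is a composition factor of $\F_{q^2}^n$, so the numbers $kd$ add up to at most $n$. Now apply the degree formulas.
\end{proof}

Conjecture 1.6 of \cite{AKOV} asserts that the degrees of $\GL_n(\oo_\ell)$ and $\GU_n(\oo_\ell)$ are given by two families of polynomials in $q$, which are exchanged up to sign by $q\mapsto-q$. The next result rules this out.

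\begin{theorem}\label{ennola}
Let $n\geq4$ and $\ell\geq2$, and set
$$
D(t)=\frac{(t-1)(t^2-1)\cdots(t^n-1)}{(t-1)(t^{n-3}-1)}.
$$
For every $\oo$ as above, $D(q)$ is a character degree of $\GL_n(\oo_\ell)$, but $|D(-q)|$ is not a character degree of $\GU_n(\oo_\ell)$.
\end{theorem}

\begin{proof}
Fix a nontrivial character $\psi$ of $\F_q$. For the first assertion we may take $\ell=2$. Let $T$ be the stabilizer in $\GL_n(\oo_2)$ of the character $1+\pi y\mapsto\psi(y_{n1})$. It consists of the $g$ that commute with $E_{1n}$ modulo $\pi$, and has index $(q^n-1)(q^{n-1}-1)/(q-1)$. The character extends to $T$ by $g\mapsto\psi(\pi^{-1}g_{n1}/g_{11})$.

The map $g\mapsto g_{11}^{-1}(g_{ij})_{i,j<n}\bmod\pi$ sends $T$ onto the affine group $\F_q^{n-2}\rtimes\GL_{n-2}(q)$. By the little group method, the latter has an irreducible character of degree $(q^{n-2}-1)\rho(1)$ for every $\rho\in\Irr\,\GL_{n-3}(q)$. Take $\rho$ cuspidal, of degree $\prod_{i=1}^{n-4}(q^i-1)$. Clifford theory gives an irreducible character of $\GL_n(\oo_2)$ of degree $D(q)$.

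For an irreducible character $\chi$ of a group $G$ with $p\nmid\chi(1)$, set $\gamma(\chi)=|G|_{p'}/\chi(1)$. Such a character restricts to a sum of linear characters on any normal $p$-subgroup. We claim that, for $G=\GU_n(\oo_\ell)$, the number $\gamma(\chi)$ is one of
\begin{equation}\label{list}
\gamma(\rho),\ \rho\in\Irr\,\U_n(q);\qquad
b_1\gamma(\rho),\ \rho\in\Irr\,\U_w(q),\ w\equiv n\bmod2;\qquad b_1.
\end{equation}

This is clear for $\ell=1$, so let $\ell\geq2$. Let $K^i$ be the congruence subgroups of $G$, and $\mathfrak u$ the space of skew hermitian matrices over $\F_{q^2}$. Then $\chi$ lies over a character $\psi_X(1+\pi^{\ell-1}y)=\psi(\tr Xy)$ of $K^{\ell-1}$, with $X\in\mathfrak u$. If $X$ is scalar, twisting by a character of the determinant lowers $\ell$. So assume $X$ is not scalar. If $\ell\geq3$, then $\psi_X$ is trivial on $[K^1,K^{\ell-2}]$, so $X$ commutes with $\mathfrak u$. This is impossible, as $\mathfrak u$ spans $M(n,\F_{q^2})$. Hence $\ell=2$.

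The orbit of $X$ has size prime to $p$. So $X$ commutes with a Sylow $p$-subgroup $\U(\mathfrak n)$ of $\U_n(q)$, where $\mathfrak n$ consists of the strictly upper triangular matrices in a suitable basis. By the Cayley transform, $X$ commutes with the skew elements of $\mathfrak n$, and these span $\mathfrak n$. Thus $X$ is a scalar plus a nonzero multiple of $E_{1n}$. Its centralizer is $\U_1(q)\times P_{n-2}$, where $P_w$ denotes the stabilizer of a nonzero isotropic vector in $\U_{w+2}(q)$.

The Clifford correspondent of $\chi$ has degree prime to $p$, so a power of its determinant extends $\psi_X$. By Gallagher's theorem, $\gamma(\chi)=b_1\gamma(\theta)$ for some $\theta\in\Irr\,P_{n-2}$ of degree prime to $p$.

Now $P_w=H_w\rtimes\U_w(q)$, where $H_w$ is a $p$-group whose abelianization, for $w\geq1$, is the natural module of $\U_w(q)$. The stabilizer of a vector in this module is $\U_w(q)$, $P_{w-2}$ or $\U_{w-1}(q)$. The last of these has index divisible by $p$ unless $w=1$. By the little group method, a value of $\gamma$ for $P_w$ is a value for $\U_w(q)$, a value for $P_{w-2}$, or $1$. As $P_0$ is a $p$-group, (\ref{list}) follows by induction.

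Suppose now that $\chi(1)=|D(-q)|$, so that $\gamma(\chi)=b_1b_{n-3}$. We observe that $\prod_{h\in H}b_h=b_1b_{n-3}$ forces $H=\{1,n-3\}$. Indeed, by Zsigmondy's theorem, each $b_h$ with $h\geq3$ has a prime divisor dividing no earlier $b_i$. This determines the members of $H$ that are at least $3$. The remaining product is $b_1$, $b_1^2$ or $b_1b_2$, and the other members are determined because $1<b_1<b_2<b_1^2$.

The first case of (\ref{list}) would therefore make $\{1,n-3\}$ a hook multiset of weight $n$. But the weight of a hook multiset is at most the sum of its members. The second case would make $\{n-3\}$ a hook multiset of weight $w$, so $w=n-3\not\equiv n\bmod2$. The third case is also impossible, as $b_{n-3}>1$.
\end{proof}

\section{Examples}

\begin{example}
Let $B$ be a finite ring of odd order with involution, and let $h$ be a nondegenerate hermitian or skew hermitian form on a finitely generated projective $B$-module $M$. The adjoint with respect to $h$ is an involution of $A=\mathrm{End}_B(M)$, and $\U(A)$ is the isometry group of $h$. So Theorem \ref{main} applies to the groups $\U(2m,B)$ of \cite{CGS}. The ring $B$ need not be commutative, local or Frobenius, and $h$ need not be hyperbolic. If $B$ has a central skew unit, as in the unramified family of \cite{CGS}, then Theorem \ref{base} applies as well.
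\end{example}

\begin{example}
Let $A=M(2,\Z/p^3)$ with the adjugate involution, so that $\U(A)=\SL_2(\Z/p^3)$. The first step of a self-dual datum chooses a character $1+p^2y\mapsto\psi(\tr Xy)$, where $X\in M(2,\F_p)$ has trace $0$. Suppose $X$ has irreducible characteristic polynomial; there are $(p-1)/2$ classes of such $X$. Then $C$ is the preimage of the field $\F_p[X]$.

The second step extends the character to $1+pC$, in one of $p$ self-dual ways, and the resulting triple is terminal. Here $V=V_+$ has order $p^2$, and $\U(\overline C)$ is cyclic of order $p+1$. Theorem \ref{main} thus recovers the $p(p^2-1)/2$ irreducible characters of degree $p^2(p-1)$.
\end{example}

\end{document}
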